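\documentclass[reqno,11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[pdfborder={0 0 0}]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sfd}{{\sf d}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CD}{{\sf CD}}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\heatw}{\mathscr H}
\newcommand{\Q}{{\sf Q}}
\newcommand{\horn}{\mathcal C}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{On the branching of geodesics in $\RCD(K,\infty)$ spaces}
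\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that geodesics in $\RCD(K,\infty)$ spaces can branch, and we find the exact lower bound on the measure of small balls which prevents this. The paper contains:
\begin{itemize}
\item[i)] A quantitative form of Gigli's relation between horizontal and vertical derivatives, valid along a single geodesic.
\item[ii)] A proof that an $\RCD(K,\infty)$ space is non-branching whenever $\mm(B_r(x))\geq e^{-C_x\omega(r)}$, with $\omega$ non-increasing and $\int_0^1\frac{\d r}{r\omega(r)}=\infty$. This includes Deng's theorem on $\RCD(K,N)$ spaces, with a short proof that uses no second order calculus.
\item[iii)] For every $\omega$ for which the integral is finite, a compact three dimensional $\RCD(K,\infty)$ space which satisfies the same volume bound and contains a branching geodesic.
\end{itemize}
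\end{abstract}

\tableofcontents

\section{Introduction}
This paper is about whether a lower Ricci curvature bound, without any bound on the dimension, prevents geodesics from branching. A metric space is \emph{non-branching} if two geodesics $\gamma,\sigma:[0,L]\to X$ which agree on $[0,t_0]$ for some $t_0>0$ agree on $[0,L]$. Here geodesics are always minimizing and have unit speed. Riemannian manifolds and Alexandrov spaces with curvature bounded from below are non-branching. The $\CD(K,N)$ spaces of Lott--Villani \cite{LV} and Sturm \cite{St} need not be, as $(\R^2,\|\cdot\|_\infty)$ shows; see also \cite{Oh}.

The $\RCD$ condition \cite{AGS14,AGMR,Gi} excludes normed spaces of this kind, and it has been natural since its introduction to ask whether it excludes branching altogether. Two main results are known. Rajala--Sturm \cite{RS} proved that $\RCD(K,\infty)$ spaces are \emph{essentially} non-branching, i.e.\ that optimal plans between absolutely continuous measures are concentrated on non-branching sets of geodesics (for a recent local version see \cite{ANRV}). This gives no information on an individual geodesic. Deng \cite{De}, extending the work of Colding--Naber \cite{CN} on Ricci limits, proved that $\RCD(K,N)$ spaces with $N<\infty$ are non-branching. His argument depends on the finiteness of $N$, and to our knowledge the case $N=\infty$ has remained open.

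We show that the answer for $N=\infty$ is negative, and that what matters is an Osgood type condition on the measure of small balls. All reference measures have full support.

\begin{theorem}[Non-branching]\label{thm:pos}
Let $(X,\sfd,\mm)$ be an $\RCD(K,\infty)$ space and let $\gamma,\sigma:[0,L]\to X$ be geodesics which agree on $[0,t_0]$ for some $t_0>0$. Put
\begin{equation}\label{eq:omega}
\omega(r):=1+\max_{x\in\{\gamma_0,\gamma_L,\sigma_L\}}\log^+\frac1{\mm(B_r(x))}.
\end{equation}
If
\begin{equation}\label{eq:osgood}
\int_0^1\frac{\d r}{r\,\omega(r)}=\infty,
\end{equation}
then $\gamma=\sigma$.
\end{theorem}

\begin{theorem}[Branching]\label{thm:neg}
Let $K\in\R$ and let $\omega:(0,1)\to[1,\infty)$ be a non-increasing function for which \eqref{eq:osgood} fails. Then there is a compact $\RCD(K,\infty)$ space $(X,\sfd,\mm)$, bi-Lipschitz to a closed half ball of $\R^3$, which contains two distinct geodesics agreeing on an initial segment and satisfies, for some $C>0$,
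\[
\mm(B_r(x))\geq e^{-C\omega(r)}\qquad\forall x\in X,\ r\in(0,1).
\]
\end{theorem}

Thus a bound $\mm(B_r(x))\geq e^{-C\omega(r)}$ forces an $\RCD(K,\infty)$ space to be non-branching if and only if \eqref{eq:osgood} holds. On a locally doubling space $\omega(r)=O(\log\frac1r)$, so every locally doubling $\RCD(K,\infty)$ space is non-branching; in particular we recover Deng's theorem. The growth $\log\frac1r\,\log\log\frac1r$ is still allowed, while $\log^{1+\eps}\frac1r$ is not.

The proof of Theorem \ref{thm:pos} rests on the central idea of Gigli's paper \cite{Gi}. Suppose that a family of curves realizes equality in the upper gradient inequality for a function $f$. Write the inequality for $f+\eps u$, subtract the equality for $f$ and divide by $\eps$. This identifies the derivative of $u$ along the curves (the \emph{horizontal} derivative) with a derivative in $\eps$ (the \emph{vertical} one), see \cite[Theorem 3.10]{Gi}. The vertical derivative does not depend on the curves. Hence two families which follow the same gradient must act in the same way on functions. In \cite{Gi} the curves have to be spread out with bounded density. We need a version for one geodesic, and we first describe it in the flat case.

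\subsection{The model case of Euclidean space}
Let $P_T=e^{T\Delta}$ be the heat semigroup of $\R^d$, let $v$ be a unit vector, $f(x):=x\cdot v$, and let $\gamma$ be any line with velocity $v$. Given $T,\tau>0$ put $\alpha:=\frac\tau{2T}$ and
\begin{equation}\label{eq:Q}
\Q u:=\frac{\d}{\d\eps}\Big|_{\eps=0}\log P_T\big((1+\eps u)e^{\alpha f}\big)=\frac{P_T(u\,e^{\alpha f})}{P_T(e^{\alpha f})}.
\end{equation}
This is a vertical derivative, and it is a Markov operator (a Doob transform of the heat flow, as in F\"ollmer's work \cite{Fo}). Completing the square in the Gaussian kernel gives $\Q u(x)=P_Tu(x+\tau v)$, hence
\begin{equation}\label{eq:flat}
P_{2T}u(\gamma_{t+\tau})=P_T(\Q u)(\gamma_t).
\end{equation}
So one and the same Markov operator moves the heat kernel forward along all these lines. Markov operators do not increase the total variation distance. Therefore, if the heat kernels centered on two such lines overlap at time $t$, they still overlap at time $t+\tau$.

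\subsection{The general case}
On an $\RCD(K,\infty)$ space we take for $f$ the distance from the common initial point of $\gamma$ and $\sigma$. The preliminary facts about the heat flow are collected in Section \ref{se:prel}.

\medskip

\noindent{\bf Section \ref{se:diff}} We prove that \eqref{eq:flat} holds up to an error of order $\sqrt{\tau\,\omega(T)}$. The role of the upper gradient inequality is played by Wang's logarithmic Harnack inequality \cite{Wa}. The fact that it is almost an equality for $e^{\alpha f}$ follows from a Laplacian comparison for the distance function. As in \cite{Gi}, this comparison comes from the convexity of the entropy. We move mass toward a ball of radius $T$ rather than toward a Dirac mass, and $\omega(T)$ takes the place of the dimension.

It follows that heat kernels which overlap at scale $T$ still overlap, at a comparable scale, after a time of order $1/\omega(T)$. Two branching geodesics would have to cross infinitely many scales in finite time, and \eqref{eq:osgood} says that this is impossible. Smoothing distance functions by the heat flow, and comparing what is transported near the two geodesics, are ideas of \cite{CN,De}. Unlike those papers, we use neither Hessian estimates nor flows of vector fields.

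\medskip

\noindent{\bf Section \ref{se:ex}} We build the example. The Euclidean metric of a half ball is modified in a thin horn, so that a curve which leaves a segment of the flat face, at the rate suggested by Section \ref{se:diff}, becomes a geodesic. The resulting negative curvature is compensated by a density which vanishes on that face. Branching for Riemannian metrics of low regularity is classical \cite{Ha}, and densities vanishing on a boundary have been used to produce singular $\RCD$ spaces, for instance in \cite{DHPW}. The work here is to obtain the curvature bound with a density that does not vanish too fast.

\section{Preliminaries}\label{se:prel}
\subsection{The heat flow}
An $\RCD(K,\infty)$ space $(X,\sfd,\mm)$ is a complete and separable metric measure space which satisfies $\CD(K,\infty)$ and whose Cheeger energy is quadratic. We write $\sfd_p:=\sfd(\cdot,p)$, $\Ent$ for the entropy relative to $\mm$, and $I_k(t):=\int_0^te^{ks}\,\d s$.

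The heat flow $\heatw_t$ acts linearly on probability measures with finite second moment. The formula $P_tu(x):=\int u\,\d\heatw_t\delta_x$ defines, at every point, a version of the heat semigroup. We use the following facts from \cite{AGS14,AGMR}. If $\Ent(\nu)<\infty$, then $t\mapsto W_2^2(\heatw_t\mu,\nu)$ is continuous on $[0,\infty)$, locally absolutely continuous on $(0,\infty)$, and
\begin{equation}\label{eq:evi}
\frac12\frac{\d}{\d t}W_2^2(\heatw_t\mu,\nu)+\frac K2W_2^2(\heatw_t\mu,\nu)\leq\Ent(\nu)-\Ent(\heatw_t\mu)\qquad\text{for a.e. }t.
\end{equation}
Moreover
\begin{equation}\label{eq:contr}
W_2(\heatw_t\delta_x,\heatw_t\delta_y)\leq e^{-Kt}\sfd(x,y),\qquad
\Lip(P_tu)\leq\frac{\sup|u|}{\sqrt{2I_{2K}(t)}},
\end{equation}
and the first inequality gives $\Lip(P_tf)\leq e^{-Kt}\Lip(f)$. If $F$ is a Borel function bounded between two positive constants, the logarithmic Harnack inequality
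\begin{equation}\label{eq:harnack}
P_t(\log F)(y)\leq\log P_tF(x)+\frac{\sfd^2(x,y)}{4I_{2K}(t)}
\end{equation}
holds for all $x,y\in X$, see \cite{AGS15}. Finally, the measure of balls grows at most like $Ce^{CR^2}$ \cite{St}. Hence for every $p\in X$ there is $C>0$ such that
\begin{equation}\label{eq:entlow}
\Ent(\mu)\geq-C-C\int\sfd_p^2\,\d\mu\qquad\text{for all }\mu.
\end{equation}

\subsection{Overlap of heat kernels}
The next lemma is standard (compare \cite[Chapter 5]{BGL}).

\begin{lemma}[Concentration]\label{le:conc}
For $f$ bounded and Lipschitz and $\alpha\in\R$ we have, at every point,
\begin{align}
\log P_te^{\alpha f}&\leq\alpha P_tf+\alpha^2I_{-2K}(t)\Lip(f)^2,\label{eq:herbst}\\
P_t(f^2)-(P_tf)^2&\leq2I_{-2K}(t)\Lip(f)^2.\label{eq:var}
\end{align}
\end{lemma}
\begin{proof}
By approximation we may assume that $f$ has bounded support. Put $f_s:=P_{t-s}f$. The chain rule for the Laplacian gives, for $0<s<t$,
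\[
\frac{\d}{\d s}P_s(e^{\alpha f_s})=\alpha^2P_s\big(e^{\alpha f_s}|\nabla f_s|^2\big)\leq\alpha^2e^{-2K(t-s)}\Lip(f)^2P_s(e^{\alpha f_s}).
\]
Gronwall's lemma yields \eqref{eq:herbst} $\mm$-a.e., and then everywhere by continuity. Expanding \eqref{eq:herbst} at $\alpha=0$ gives \eqref{eq:var}.
\end{proof}

We measure the overlap of heat kernels by the total variation distance
\[
D_T(x,y):=\sup\big\{|P_Tu(x)-P_Tu(y)|\ :\ u:X\to[0,1]\text{ Borel}\big\}.
\]
The minimum of the measures $\heatw_T\delta_x$ and $\heatw_T\delta_y$ has mass $1-D_T(x,y)$. Since $\heatw_T\delta_x\to\delta_x$ as $T\downarrow0$,
\begin{equation}\label{eq:sep}
x\neq y\qquad\Longrightarrow\qquad\lim_{T\downarrow0}D_T(x,y)=1.
\end{equation}
Fix $T_0\in(0,\frac12]$ such that $t/2\leq I_{\pm2K}(t)\leq2t$ for all $t\leq1024\,T_0$.

\begin{lemma}[Improvement of the overlap]\label{le:improve}
If $T\leq T_0$ and $D_T(x,y)\leq\frac12$, then $D_{1025T}(x,y)\leq\frac14$.
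\end{lemma}
\begin{proof}
Let $u:X\to[0,1]$ be Borel and $w:=P_{1024T}u$. By \eqref{eq:contr}, $\Lip(w)^2\leq(1024\,T)^{-1}$. By \eqref{eq:var}, the variance of $w$ under $\heatw_T\delta_x$ and under $\heatw_T\delta_y$ is at most $1/256$. The minimum $\kappa$ of these measures has mass at least $\frac12$, so
\[
\frac12|P_Tw(x)-P_Tw(y)|\leq\int|w-P_Tw(x)|\,\d\kappa+\int|w-P_Tw(y)|\,\d\kappa\leq\frac1{16}+\frac1{16}.\qedhere
\]
\end{proof}

\section{Differentiation along a single geodesic}\label{se:diff}
\subsection{Laplacian comparison without a dimension bound}
On an $\RCD(0,N)$ space one has $\Delta\sfd_p\leq(N-1)/\sfd_p$ \cite[Corollary 5.15]{Gi}. For $N=\infty$ the following statement is a substitute at scale $T$.

\begin{proposition}[Comparison estimate]\label{prop:comp}
Let $(X,\sfd,\mm)$ be an $\RCD(K,\infty)$ space, $p\in X$ and $0<\rho<L$. There is $C>0$ such that, for $T\in(0,1]$ and $\rho\leq\sfd_p(x)\leq L$,
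\[
P_T\sfd_p(x)\leq\sfd_p(x)+CT\Big(1+\log^+\frac1{\mm(B_T(p))}\Big).
\]
\end{proposition}
\begin{proof}
Call $\Lambda$ the quantity in brackets and let $\nu$ be the normalized restriction of $\mm$ to $B_T(p)$. Then $\Ent(\nu)\leq\Lambda$ and $W_2(\nu,\delta_p)\leq T\leq1$. Put $w(s):=W_2^2(\heatw_s\delta_x,\nu)$. By \eqref{eq:entlow} we have $\Ent(\heatw_s\delta_x)\geq-C(1+w(s))$, so \eqref{eq:evi} gives $w'\leq C(w+\Lambda)$. Since $w(0)\leq(\sfd_p(x)+T)^2$, Gronwall's lemma yields $w(T)\leq\sfd_p^2(x)+CT\Lambda$. Therefore
\[
P_T\sfd_p(x)\leq W_2(\heatw_T\delta_x,\delta_p)\leq\sqrt{w(T)}+T\leq\sfd_p(x)+\frac{CT\Lambda}{2\rho}+T.\qedhere
\]
\end{proof}

For the rest of this section $\gamma,\sigma,t_0,\omega$ are as in Theorem \ref{thm:pos}, with $t_0<L$. We fix $t_1\in(t_0,L)$ and put
\[
p:=\gamma_0=\sigma_0,\qquad f:=\min\{\sfd_p,L\}.
\]
Constants may depend on these data, but not on the parameters $t,\tau,T$ below.

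\begin{corollary}\label{cor:two}
For $\xi\in\{\gamma,\sigma\}$, $t\in[t_0,t_1]$ and $T\in(0,1]$ we have $|P_Tf(\xi_t)-t|\leq CT\omega(T)$.
\end{corollary}
\begin{proof}
With $q:=\xi_L$ we have $L-\sfd_q\leq f\leq\sfd_p$ on $X$, and all three functions equal $t$ at $\xi_t$. Apply Proposition \ref{prop:comp} to $p$ and to $q$.
\end{proof}

\subsection{Horizontal and vertical derivatives}
We can now prove the approximate form of \eqref{eq:flat}. The operator $\Q$ depends on $f,\tau,T$ but not on the geodesic, and this is what will be used.

\begin{theorem}[Horizontal and vertical derivatives along a geodesic]\label{thm:horver}
There is $C_1>0$ with the following property. Let $0<T\leq T_0$ and $t_0\leq t\leq t+\tau\leq t_1$, and assume that
\[
E:=C_1\tau\,\omega(T)\leq\tfrac14.
\]
Define $\Q$ by \eqref{eq:Q}, with $\alpha:=\frac\tau{2T}$. Then for $\xi\in\{\gamma,\sigma\}$ and every Borel function $u:X\to[-1,1]$,
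\begin{equation}\label{eq:horver}
\big|P_{2T}u(\xi_{t+\tau})-P_T(\Q u)(\xi_t)\big|\leq2\sqrt E.
\end{equation}
\end{theorem}
\begin{proof}
If $\tau=0$ then $\Q=P_T$ and there is nothing to prove. Let $\tau>0$ and put $x:=\xi_t$, $y:=\xi_{t+\tau}$. For $|\eps|\leq\frac12$ consider
\[
F:=(1+\eps u)e^{\alpha f}.
\]
Integrate \eqref{eq:harnack} against an optimal coupling of $\heatw_T\delta_x$ and $\heatw_T\delta_y$. By \eqref{eq:contr},
\begin{equation}\label{eq:pert}
P_{2T}(\log F)(y)\leq P_T(\log P_TF)(x)+\frac{e^{-2KT}\tau^2}{4I_{2K}(T)}\leq P_T(\log P_TF)(x)+\frac{\tau^2}{4T}+C\tau^2.
\end{equation}
For $\eps=0$ this is almost an equality. Indeed, \eqref{eq:herbst} and Corollary \ref{cor:two} give
\[
\begin{split}
P_T(\log P_Te^{\alpha f})(x)-P_{2T}(\alpha f)(y)&\leq\alpha\big(P_{2T}f(x)-P_{2T}f(y)\big)+\alpha^2I_{-2K}(T)\\
&\leq-\frac{\tau^2}{2T}+C\tau\omega(T)+\frac{\tau^2}{4T}+C\tau^2.
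\end{split}
\]
Now $\log F=\log(1+\eps u)+\alpha f$ and $\log P_TF=\log(1+\eps\Q u)+\log P_Te^{\alpha f}$. When we insert the last estimate in \eqref{eq:pert}, the terms of order $\tau^2/T$ cancel. As $\tau\leq L$ and $\omega\geq1$, for a suitable $C_1$ we are left with
\[
P_{2T}\big(\log(1+\eps u)\big)(y)\leq P_T\big(\log(1+\eps\Q u)\big)(x)+E.
\]
Since $a-a^2\leq\log(1+a)\leq a$ for $|a|\leq\frac12$, this implies
\[
\eps\big(P_{2T}u(y)-P_T(\Q u)(x)\big)\leq\eps^2+E.
\]
Take $\eps=\pm\sqrt E$.
\end{proof}

\subsection{Proof of non-branching}
\begin{proof}[Proof of Theorem \ref{thm:pos}]
Write $D_T(t):=D_T(\gamma_t,\sigma_t)$. If $u$ takes values in $[0,1]$, then so does $\Q u$. Hence \eqref{eq:horver}, applied to both geodesics, gives
\[
D_{2T}(t+\tau)\leq D_T(t)+4\sqrt{C_1\tau\,\omega(T)}
\]
under the assumptions of Theorem \ref{thm:horver}. Put $c:=(256\,C_1)^{-1}$ and $M:=2050$. Together with Lemma \ref{le:improve}, this shows that for $2T\leq T_0$ and $t_0\leq t\leq t+\tau\leq t_1$,
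\begin{equation}\label{eq:step}
D_T(t)\leq\frac14\quad\text{and}\quad\tau\leq\frac c{\omega(T)}\qquad\Longrightarrow\qquad D_{MT}(t+\tau)\leq\frac14.
\end{equation}
Fix $T_*\in(0,T_0]$. Since $\omega$ is monotone, \eqref{eq:osgood} says that $\sum_{k\geq1}1/\omega(M^{-k}T_*)=\infty$. Choose $n$ with
\[
\sum_{k=1}^n\frac c{\omega(M^{-k}T_*)}\geq t_1-t_0.
\]
We have $D_{M^{-n}T_*}(t_0)=0$, because $\gamma_{t_0}=\sigma_{t_0}$. Applying \eqref{eq:step} $n$ times we obtain $D_{T_*}(t_1)\leq\frac14$. This holds for all small $T_*$, so \eqref{eq:sep} gives $\gamma_{t_1}=\sigma_{t_1}$. Since $t_1\in(t_0,L)$ was arbitrary, $\gamma=\sigma$.
\end{proof}

\section{A branching space}\label{se:ex}
In this section $K$ and $\omega$ are as in Theorem \ref{thm:neg}. We first replace $\omega$ by a more regular function of the variable $\ell=\log\frac1r$. By Lemma \ref{le:reg} in the Appendix, there is a smooth non-decreasing $S:(0,\infty)\to[1,\infty)$ such that
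\begin{equation}\label{eq:S}
S(\ell)\leq C\omega(e^{-\ell}),\qquad\int_0^\infty\frac{\d\ell}{S(\ell)}<\infty,\qquad\Lip(\sqrt S)\leq1,\qquad|S''|\leq\frac{S'}4\ \text{ for large }\ell.
\end{equation}
In particular $S'\leq2\sqrt S$, $S(\ell)\leq C\ell^2$ for large $\ell$, and $S(\ell)/\ell\to\infty$.

The construction has two parameters. First $b\geq2$ is chosen large, and we put $H:=e^b$. Then $\delta>0$ is chosen small, depending on $b$. We work on
\[
U:=\{(t,y,z)\in\R^3\ :\ t^2+y^2+z^2<\delta^2,\ z>0\}.
\]
Constants, including those in $O(\cdot)$, are independent of $b$ and $\delta$ unless we say otherwise. By $o(1)$ we denote a quantity which tends to $0$ uniformly on $U$ as $\delta\downarrow0$, for fixed $b$. Subscripts on functions denote partial derivatives, the indices $i,j$ range in $\{y,z\}$, and $\Delta_\perp:=\partial_y^2+\partial_z^2$.

\subsection{The metric}
Let $\vartheta(\ell):=\int_\ell^\infty\frac{\d u}{S(u)}$. For small $t>0$ define
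\[
\lambda(t):=\vartheta^{-1}(t),\qquad r(t):=e^{-\lambda(t)},\qquad\beta(t):=S(\lambda(t)),
\]
and put $r(t):=0$ for $t\leq0$. Then $r'=\beta r$. By \eqref{eq:S} we have $r''=O(r\beta^2)$, $r'''=O(r\beta^3)$, and $r^a\beta^k=o(1)$ for all $a,k>0$.

Fix smooth functions $\chi,\Theta,\varphi:\R\to[0,1]$ such that:
\begin{itemize}
\item $\chi=1$ on $[\frac78,\frac98]$ and $\chi=0$ outside $[\frac34,\frac54]$;
\item $\Theta=1$ on $[\frac34,\frac78]\cup[\frac98,\frac54]$, $\Theta(1)=0$, and $\Theta=0$ outside $[\frac12,\frac32]$;
\item $\varphi=1$ on $(-\infty,\frac12]$ and $\varphi=0$ on $[1,\infty)$.
\end{itemize}
For $t>0$ put $\eta:=y/r(t)$, $\zeta:=z/r(t)$ and
\[
h:=r'\,(y-r)\,\chi(\eta)\,\varphi(\zeta/H),\qquad w:=\big(\Theta(\eta)-\zeta^2\big)^+.
\]
For $t\leq0$ put $h:=0$ and $w:=0$. We define
\begin{equation}\label{eq:metric}
g:=A^2\,\d t^2+\d y^2+\d z^2,\qquad A:=B+(r')^2w^3,\qquad B:=\frac{1+h_t}{\sqrt{1-h_y^2-h_z^2}}.
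\end{equation}
The term $B$ is responsible for the branching. The term $(r')^2w^3$ will be needed for the curvature bound.

We have $A=1$ outside the horn $\horn:=\{t>0,\ \frac12\leq\eta\leq\frac32,\ \zeta\leq H\}$. In $\horn$ we have $h=O(r^2\beta)$. Each derivative in $t$ costs a factor $O(\beta)$, and each derivative in $y$ or $z$ costs a factor $O(1/r)$. Hence, in $\horn$,
\begin{equation}\label{eq:sizes}
A-1=O(r^2\beta^2),\qquad A_t=O(r^2\beta^3),\qquad A_i=O(r\beta^2),\qquad A_{ij}=O(\beta^2).
\end{equation}
The closure of $\horn$ meets $\{t=0\}$ only at the origin. Thus $A$ is of class $C^2$ on $U$, and $A$ and $h$ are continuous on $\overline U$. Let $(X,\sfd)$ be the completion of $U$ for the length distance of $g$. Since $A=1+o(1)$, this space is $\overline U$ with a distance bi-Lipschitz to the Euclidean one.

\begin{lemma}[The two geodesics]\label{le:geo}
The curves $\gamma_t:=(t,0,0)$ and $\sigma_t:=(t,r(t),0)$, $|t|\leq\delta/2$, are geodesics of $(X,\sfd)$. They agree exactly for $t\leq0$.
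\end{lemma}
\begin{proof}
Let $f:=t+h$. Since $A\geq B$, on $U$ we have
\[
|\nabla f|_g^2=\frac{(1+h_t)^2}{A^2}+h_y^2+h_z^2\leq1,
\]
so $f$ is $1$-Lipschitz on $X$. Also $f(\gamma_t)=f(\sigma_t)=t$. Along $\gamma$ we have $A=1$. Along $\sigma$, for $t>0$, we have $w=0$, $h_t=-(r')^2$, $h_y=r'$ and $h_z=0$, whence $A^2+(r')^2=1$. So both curves have unit speed for $g$. Translating them slightly in the $z$ direction and using the continuity of $A$, we see that they are $1$-Lipschitz for $\sfd$. As $f$ grows along them with unit rate, they are geodesics.
\end{proof}

The next estimate shows how a density that decays fast enough toward $\{z=0\}$ can compensate for $\Delta_\perp A$.

\begin{lemma}\label{le:focus}
There is $C_0>0$ such that for $\Lambda\geq C_0$ and $\theta\in[0,1]$ we have, in $\horn$,
\[
\Lambda\frac{A_z}z+\theta\Delta_\perp A\leq
\begin{cases}
C_0\beta^2\zeta^2&\text{if }\zeta\leq1,\\
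C_0\beta^2(1+\Lambda H^{-2})&\text{if }1\leq\zeta\leq H.
\end{cases}
\]
\end{lemma}
\begin{proof}
If $\zeta\geq1$ then $A=B$. The derivative $B_z$ vanishes for $\zeta<H/2$, and elsewhere it is $O(r\beta^2/H)$. Thus $A_z/z=O(\beta^2H^{-2})$, and the claim follows from \eqref{eq:sizes}.

Let $\zeta\leq1$. Here $B$ does not depend on $z$, so $A_z/z=-6\beta^2w^2$. Moreover
\[
\Delta_\perp\big((r')^2w^3\big)=\beta^2\big(6w(\Theta')^2+3w^2\Theta''+24w\zeta^2-6w^2\big).
\]
Since $\Theta$ is non-negative with bounded second derivative, $(\Theta')^2\leq C\Theta\leq C(w+\zeta^2)$. So the last expression is at most $C\beta^2(w^2+\zeta^2)$.

The function $B$ is affine in $y$ where $\chi$ is locally constant. At the other points $\Theta=1$, hence $w^2+\zeta^2\geq\frac34$, and $B_{yy}=O(\beta^2)$. In all cases $\Delta_\perp A\leq C_0\beta^2(w^2+\zeta^2)$, and the term $-6\Lambda\beta^2w^2$ absorbs $C_0\beta^2w^2$.
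\end{proof}

\subsection{The measure}
On $U$ put $\ell:=\log\frac1z$. From now on $S,S',S''$ are evaluated at this $\ell$. Let
\[
s:=t-\vartheta(\ell),\qquad x:=Ss,\qquad q:=\sqrt{b^2+x^2},
\]
and define
\begin{equation}\label{eq:V}
\Phi:=b^6\ell+b^2q+S(s^2+y^2),\qquad Y:=(y^2+z^2)^{3/4},\qquad V:=\Phi+Y.
\end{equation}
The reference measure is $\mm:=e^{-V}{\rm vol}_g$. The term $b^2q$ is very convex in $t$ near the surface $\{z=r(t)\}$, where Lemma \ref{le:focus} leaves an error of order $\beta^2$. We write $\Phi_\ell=-z\Phi_z$ for the derivative in $\ell$.

\begin{lemma}\label{le:Phi}
For $b$ large and $\delta$ small the following hold.
\begin{itemize}
\item[i)] On $U$ we have $\Phi_{tt},\Phi_{yy},\Phi_{zz}\geq S$, $\ \Phi_\ell\geq b^6/2$ and $|\Phi_t|+|\Phi_y|=O(b^2S)$.
\item[ii)] On $U$ we have $\Phi_{ty}=0$, $\ \Phi_{tz}^2=O(b^{-2})\Phi_{tt}\Phi_{zz}$ and $\Phi_{yz}^2=O(b^{-2})\Phi_{yy}\Phi_{zz}$.
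\item[iii)] In $\horn$ we have $\Phi_{tt}\geq c\,b\beta^2\min\{1,\zeta^2\}$ for a constant $c>0$. At the points of $\horn$ with $\zeta\geq1$ we also have $\Phi_\ell\leq2b^6$.
\end{itemize}
\end{lemma}
\begin{proof}
Note that $s=o(1)$, $s_\ell=1/S$, $x_t=S$ and $x_\ell=1+S's=1+xS'/S$. Put
\[
P:=S'\Big(b^2\frac{xs}q+s^2+y^2\Big)\geq0.
\]
Direct computation gives
\begin{gather*}
\Phi_t=b^2S\frac xq+2x,\qquad\Phi_{tt}=\frac{b^4S^2}{q^3}+2S,\qquad\Phi_y=2Sy,\qquad\Phi_{yy}=2S,\\
\Phi_\ell=b^6+P+O(b^2),\qquad\Phi_{\ell\ell}=\frac{b^4x_\ell^2}{q^3}+S''\Big(b^2\frac{xs}q+s^2+y^2\Big)+O(b^2)\geq-\frac P4-O(b^2).
\end{gather*}
Therefore
\begin{equation}\label{eq:zz}
z^2\Phi_{zz}=\Phi_\ell+\Phi_{\ell\ell}\geq b^6/2.
\end{equation}
Since $z^2S=o(1)$, this proves $(i)$.

Next, using $b^2|x|\leq q^3$,
\[
\Phi_{t\ell}=b^2S'\frac xq+\frac{b^4Sx_\ell}{q^3}+2x_\ell=\frac{b^4S}{q^3}+O(b^2S'+1).
\]
As $b^4/q^3\leq b$ and $(S')^2\leq4S$, we get $\Phi_{t\ell}^2=O(b^4)\Phi_{tt}$. Also $\Phi_{y\ell}^2=4(S')^2y^2=O(1)\Phi_{yy}$. Together with \eqref{eq:zz}, this gives $(ii)$.

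For $(iii)$ put $u:=\ell-\lambda(t)=-\log\zeta$, and observe that
\[
x=S(\ell)\int_{\lambda(t)}^\ell\frac{\d v}{S(v)}.
\]
If $1\leq\zeta\leq H$, then $-b\leq u\leq0$. The monotonicity of $S$ gives $|x|\leq b$, and $\sqrt S\geq\sqrt\beta-b$ gives $S\geq\beta/2$ for small $\delta$. Hence $\Phi_{tt}\geq b\beta^2/12$. Moreover $P=o(1)$, because $s=x/S$, $S'/S=o(1)$ and $S'y^2=O(\beta r^2)$. So $\Phi_\ell\leq2b^6$.

If $\zeta\leq1$, then $u\geq0$ and $\beta\leq S\leq\beta(1+u)^2$. Thus $0\leq x\leq u(1+u)^2$, and
\[
\Phi_{tt}\geq\frac{b\beta^2}{(1+x^2)^{3/2}}\geq c\,b\beta^2e^{-2u}=c\,b\beta^2\zeta^2.\qedhere
\]
\end{proof}

\subsection{The curvature bound}
\begin{proposition}\label{prop:ric}
For $b$ large and $\delta$ small, and for every $\theta\in[0,1]$,
\[
\Hess_gV+\theta\Ric_g\geq\frac S4\,g\qquad\text{on }U.
\]
\end{proposition}
\begin{proof}
For a metric of the form \eqref{eq:metric}, the non-zero Christoffel symbols are
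\[
\Gamma^t_{tt}=\frac{A_t}A,\qquad\Gamma^t_{ti}=\Gamma^t_{it}=\frac{A_i}A,\qquad\Gamma^i_{tt}=-AA_i.
\]
The Ricci tensor is given by $\Ric(\partial_t,\partial_t)=-A\Delta_\perp A$, $\Ric(\partial_t,\partial_i)=0$ and $\Ric(\partial_i,\partial_j)=-A_{ij}/A$. So the tensor $\mathcal T:=\Hess_gV+\theta\Ric_g$ has components
\begin{align*}
\mathcal T(\partial_t,\partial_t)&=\Phi_{tt}-A\Big(\Phi_\ell\frac{A_z}z+\theta\Delta_\perp A\Big)-\frac{A_t}A\Phi_t+A\big(A_y\Phi_y+A_yY_y+A_zY_z\big),\\
\mathcal T(\partial_t,\partial_i)&=\Phi_{ti}-\frac{A_i}A\Phi_t,\\
\mathcal T(\partial_i,\partial_j)&=\Phi_{ij}+\Big(Y_{ij}-\theta\frac{A_{ij}}A\Big).
\end{align*}
Outside $\horn$ all derivatives of $A$ vanish. We estimate the remaining terms in three groups.

First, take $b$ so large that $b^6/2\geq C_0$ and $2b^6\leq H^2$. Lemma \ref{le:focus} with $\Lambda=\Phi_\ell$ and Lemma \ref{le:Phi} give, in $\horn$,
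\[
\Phi_\ell\frac{A_z}z+\theta\Delta_\perp A\leq2C_0\beta^2\min\{1,\zeta^2\}\leq\frac Cb\,\Phi_{tt}.
\]
Second, by \eqref{eq:sizes} and Lemma \ref{le:Phi}$(i)$, the other terms containing $A_t$ or $A_i$ in the first two components are $o(1)S$.

Third, $(Y_{ij})\geq\frac34(y^2+z^2)^{-1/4}\,{\rm Id}$. In $\horn$ this is at least $\frac12(Hr)^{-1/2}\,{\rm Id}$, which dominates $(A_{ij}/A)=O(\beta^2)$ for small $\delta$. So the matrix $(Y_{ij}-\theta A_{ij}/A)$ is non-negative on $U$.

Let $\mathcal D:={\rm diag}(\Phi_{tt},\Phi_{yy},\Phi_{zz})$. By Lemma \ref{le:Phi}, $\mathcal D\geq S\,{\rm Id}$ and the Euclidean Hessian of $\Phi$ is at least $(1-O(1/b))\mathcal D$. Hence
\[
\mathcal T\geq\big(1-O(1/b)-o(1)\big)\mathcal D\geq\frac S2\,{\rm Id}\geq\frac S4\,g.\qedhere
\]
\end{proof}

\subsection{Conclusion}
We use two known facts. A compact connected smooth Riemannian manifold with convex boundary, endowed with a measure $e^{-V}{\rm vol}$ such that $V$ is smooth and $\Ric+\Hess V\geq K$, is an $\RCD(K,\infty)$ space \cite{St,Han}. The $\RCD(K,\infty)$ condition is stable under measured Gromov--Hausdorff convergence \cite{AGS14,GMS}.

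\begin{proof}[Proof of Theorem \ref{thm:neg}]
Fix $b$ and $\delta$ as in Proposition \ref{prop:ric}, with $\delta$ so small that $S(\log\frac1\delta)>4|K|$. Then $\Hess_gV>0$ and $\Ric_g+\Hess_gV>Kg$ on $U$. From now on constants may depend on $b$ and $\delta$.

\smallskip
\emph{The $\RCD$ condition.} By \eqref{eq:sizes} the Christoffel symbols are $o(1)$. So we may assume that $t^2+y^2+z^2$ is convex for $g$. Then
\[
F:=V+\frac1{\delta^2-t^2-y^2-z^2}
\]
is a smooth proper function on $U$, bounded from below, with $\Hess_gF>0$. It has exactly one critical point. Hence for large $k$ the set $X_k:=\{F\leq k\}$ is a compact connected manifold with smooth strictly convex boundary. Endow it with its length distance and with the restriction of $\mm$.

On $X_k$ we can approximate $A$ in $C^2$ by smooth functions. This preserves the strict inequalities $\Hess F>0$ and $\Ric+\Hess V>K$. By the two facts recalled above, $X_k$ is an $\RCD(K,\infty)$ space.

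Shortest curves in $X_k$ are geodesics of $g$, because the boundary is strictly convex. Along them $F$ is convex. So for $k'\geq k$, a shortest curve in $X_{k'}$ between two points of $X_k$ stays in $X_k$. Every curve in $U$ lies in some $X_{k'}$, hence the length distance of $X_k$ is the restriction of $\sfd$. The sets $X_k$ increase to $U$, which is dense in $X$ and carries the finite measure $\mm$. Thus $X_k\to X$ in the measured Gromov--Hausdorff sense, and $(X,\sfd,\mm)$ is an $\RCD(K,\infty)$ space.

\smallskip
\emph{The volume bound.} By \eqref{eq:V} and $\ell\leq CS(\ell)$, we have $V\leq CS(\log\frac1z)$ on $U$. For small $\rho$, every ball $B_\rho(p)\subset X$ contains a Euclidean ball of radius $c\rho$ lying in $U\cap\{z\geq c\rho\}$. Since $\sqrt S$ is $1$-Lipschitz,
\[
\mm(B_\rho(p))\geq c\rho^3\exp\Big(-CS\big(\log\tfrac1{c\rho}\big)\Big)\geq\exp\Big(-C'S\big(\log\tfrac1\rho\big)\Big)\geq e^{-C''\omega(\rho)}.
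\]
As $\omega\geq1$, the bound extends to all $\rho\in(0,1)$ after enlarging the constant.

\smallskip
The branching geodesics are given by Lemma \ref{le:geo}.
\end{proof}

\begin{remark}
The two geodesics lie in the negligible set $\{z=0\}$, so there is no conflict with the essential non-branching proved in \cite{RS}. The proof also shows that $X$ is a limit of smooth weighted three dimensional manifolds with convex boundary and $\Ric+\Hess V\geq K$. Thus branching occurs already for limits of smooth spaces.
\end{remark}

\begin{remark}
In the example, the distance between $\gamma_t$ and $\sigma_t$ is comparable to $r(t)$, and near the value $e^{-\ell}$ it needs a time of order $1/S(\ell)$ to double. This is the time step that appears in \eqref{eq:step}.
\end{remark}

\appendix
\section{Regularization of the volume profile}
\begin{lemma}\label{le:reg}
Let $\omega:(0,1)\to[1,\infty)$ be non-increasing, with $\int_0^1\frac{\d r}{r\omega(r)}<\infty$. Then there is a smooth non-decreasing function $S:(0,\infty)\to[1,\infty)$ which satisfies \eqref{eq:S}.
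\end{lemma}
\begin{proof}
Put $a(\ell):=\sqrt{\omega(e^{-\ell})}$ for $\ell>0$ and $a(\ell):=1$ for $\ell\leq0$. Then $a$ is non-decreasing and $\int_0^\infty a^{-2}<\infty$. The function
\[
\bar a(\ell):=\inf_{u\in\R}\big(a(u)+|\ell-u|\big)
\]
is non-decreasing and $1$-Lipschitz, with $1\leq\bar a\leq a$. For every $j\geq0$,
\[
\big|\{\ell>0:\bar a(\ell)<2^j\}\big|\leq\big|\{\ell>0:a(\ell)<2^j\}\big|+2^j.
\]
Multiplying by $4^{-j}$ and summing over $j$ gives $\int_0^\infty\bar a^{-2}<\infty$.

Let $k$ be the probability density on $\R$ proportional to $1/\cosh(u/10)$, so that $|k'|\leq k/10$. The convolution $v:=\bar a*k$ is smooth and satisfies
\[
v\geq1,\qquad|v-\bar a|\leq C,\qquad0\leq v'\leq1,\qquad|v''|=|\bar a'*k'|\leq v'/10.
\]
Put $S:=v^2$. The first three properties in \eqref{eq:S} follow at once. For the last one, note that $|S''|\leq2(v')^2+2v|v''|\leq(\frac1v+\frac1{10})S'$ and that $v(\ell)\to\infty$ as $\ell\to\infty$.
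\end{proof}

\end{document}
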